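\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}

\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Leb}{Leb}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}

\title{Roughness of interacting dimers and of tilted Ising interfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We prove that two families of non-solvable random interfaces are
  rough at almost every slope. The first consists of dimer models on
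  periodic bipartite plane graphs, such as periodic rail yard graphs,
  with a monotone interaction of arbitrary strength. The second is the
  interface of the three-dimensional Ising model, at any temperature
  below the critical one.

  For almost every slope and uniformly in the boundary condition, the
  mean square width of the interface in a box of size $L$ is at least
  $c\log L$ along a subsequence, and at least
  $\log L/(\log\log L)^3$ for all large $L$. In particular, almost
  no direction carries an Ising Gibbs state with an interface of
  bounded width.

  The proof places the interface in a weak confining field. A sum rule
  bounds the range of correlations on average over the slope, and a
  mutual information estimate then shows that every length scale
  contributes to the free energy of confinement.
\end{abstract}

\maketitle

\section{Introduction}

Dimer coverings of a bipartite plane graph are discrete random
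surfaces. When the graph is periodic and the model is in a liquid
phase, these surfaces are rough: the variance of the height difference
between two faces grows like the logarithm of their distance
\cite{KOS}. The proof rests on determinantal formulas. For rail yard
graphs, such formulas were derived from the boson-fermion
correspondence by Boutillier, Bouttier, Chapuy, Corteel and Ramassamy
\cite{BBCCR}, who conclude by asking about interacting deformations of
their models. Determinants are then no longer available, and the first
thing one wants to know is whether roughness survives.

We consider two deformations. In the first, one adds to the dimer
weights an energy which depends on height differences between nearby
faces. The second is older. Lozenge tilings are the ground states of
the three-dimensional Ising model with tilted boundary conditions, see
\cite{CK}, and a positive temperature adds overhangs to the surface and
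bubbles on both sides of it. Dobrushin \cite{Dob} proved that the
horizontal Ising interface is rigid at low temperature, see also
\cite{vB}. A tilted interface is instead expected to be rough at all
temperatures below the critical one, with the logarithmic mean square
width predicted by capillary wave theory \cite{BLS}. We prove the lower
bound in this prediction for almost every slope, in the form stated in
Theorem~\ref{thm:main}, for both deformations.

Let us review what was known. For weakly interacting dimers, Giuliani,
Mastropietro and Toninelli \cite{GMT1,GMT2} proved Gaussian free field
fluctuations by constructive renormalization, see also \cite{GMRT}. At
zero slope, logarithmic fluctuations are known for several height
functions, starting with \cite{FS}. For the six-vertex model see
\cite{DKMO}, and \cite{OAI} for the scaling limit. At nonzero slope and
low temperature, the basic result is that of Sheffield \cite{She}. It
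gives roughness, without a rate, for convex nearest-neighbour
potentials at all slopes outside a lattice, and its proof uses the
planarity of level lines. Laslier and Lubetzky \cite{LL} obtained the
Gaussian free field for a perturbation of the tilted solid-on-solid
model at low temperature, and we refer to their paper for the
background on tilted interfaces. For the three-dimensional Ising model
at a positive subcritical temperature, we are not aware of an earlier
proof of roughness.

Our argument uses neither level lines nor expansions. We attract the
interface to a plane by a field of strength $\mu$. Correlations are
nonnegative by the FKG inequality, and their second moment in space is
bounded by the second derivative of a free energy with respect to the
slope. That free energy is convex, so the second derivative is bounded
on average. For most slopes, it is therefore cheap to corrugate the
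attracting plane at random on the scale $\mu^{-1/2}$. The interface
follows the corrugation and thus carries information about it. This
information is a lower bound for the free energy cost of confinement,
and adding up the dyadic values of $\mu$ produces the logarithm.

Several ingredients have ancestors. Our sum rules are lattice forms of
the relations of Triezenberg and Zwanzig \cite{TZ} and of Wertheim
\cite{Wer} for a fluid interface under gravity. The convexity comes
from averaging a submodular function over shifts, as in \cite{Lov}. The
idea that regularity of the free energy in the slope forces
fluctuations was used in \cite{DKMO}, together with the Bethe ansatz
and crossing estimates. The information inequality is the one behind
Fano's method in statistics \cite{CT}.

The result has clear limits. It does not identify the exceptional
slopes, so it says nothing about a prescribed direction such as
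$(1,1,1)$. It bounds a second moment from below, and gives neither an
upper bound nor a scaling limit.

The paper is organized as follows. Section~\ref{sec:main} defines the
height models (Subsection~\ref{sec:heights}) and the Ising interface
(Subsection~\ref{sec:ising}), and states the results
(Subsection~\ref{sec:results}). Section~\ref{sec:field} introduces the
confining field and proves the sum rules. Section~\ref{sec:cost} bounds
the cost of confinement from below and deduces the main theorem. The
remaining input is an upper bound on this cost in terms of the width.
It is proved in Section~\ref{sec:upheight} for height models and in
Section~\ref{sec:upising} for the Ising model. Section~\ref{sec:conc}
lists open questions, and Appendix~\ref{sec:bulk} contains two
estimates on the pure Ising phases.

\section{Basic definitions and main results}
\label{sec:main}

We write $\Lambda_L=\{1,\ldots,L\}^2$, and we measure distances with the
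sup norm. Points of $\Z^3$ are written $z=(x,k)$ with $x\in\Z^2$ and
$k\in\Z$.

\subsection{Interacting dimers}
\label{sec:heights}

We describe the models through their height functions, in a setting
close to that of \cite{LT}.

\begin{Def}
  A \emph{monotone height model} consists of a finite-index subgroup
  $\mathcal L$ of $\Z^2$, an integer $n_0$, and two
  $\mathcal L$-invariant families:
  \begin{itemize}
  \item \emph{constraints} $d(x,y)\in\Z\cup\{+\infty\}$ for $x\neq y$,
    finite for nearest neighbours and infinite for $|x-y|>n_0$;
  \item \emph{interactions} $\Phi_A:\Z^A\to\R$ for $A\subset\Z^2$ of
    diameter at most $n_0$, such that $\Phi_A(h+1)=\Phi_A(h)$ and
    \[
      \Phi_A(h\vee h')+\Phi_A(h\wedge h')\leq\Phi_A(h)+\Phi_A(h').
    \]
  \end{itemize}
\end{Def}

An integer-valued function $h$ is \emph{admissible} if
$h(y)-h(x)\leq d(x,y)$ for all $x\neq y$. A probability measure $\nu$ on
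admissible functions is \emph{Gibbs in $\Lambda$} if, given $h$ outside
$\Lambda$, it gives to the admissible extensions probabilities
proportional to $\exp(-\sum_{A\cap\Lambda\neq\emptyset}\Phi_A(h))$. The
boundary condition is arbitrary and may be random. The \emph{slope set}
$\cS$ is the open set of $s\in\R^2$ for which some
$\mathcal L$-periodic function $p$ satisfies
\begin{equation}
  \label{eq:slack}
  s\cdot(y-x)+p(y)-p(x)<d(x,y)\qquad\text{for all }x\neq y.
\end{equation}
The \emph{minimal mean square width} at slope $s$ is
\begin{equation}
  \label{eq:Vheight}
  V_L(s)=\inf_{\nu,\,t}\ \frac1{L^2}\sum_{x\in\Lambda_L}
  \nu\big[(h(x)-s\cdot x-t)^2\big],
\end{equation}
where $t\in\R$ and $\nu$ is Gibbs in $\Lambda_L$.

Periodic bipartite dimer models fit this definition, with linear
$\Phi_A$. For a rail yard graph with periodic LR, sign and weight
sequences, let $h(m,y)$ count the black marbles above level $y$ in the
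$m$-th Maya diagram, up to an additive constant \cite[Section~3]{BBCCR}.
Then $h(m,y)-h(m,y+1)\in\{0,1\}$, and each column imposes two further
inequalities. For a column of type $R+$ they read
$h(m+1,y+1)\leq h(m,y)\leq h(m+1,y)$. To such a model one may add any
periodic finite-range sum of convex functions of the differences
$h(x)-h(y)$, with no restriction on their size. The six-vertex model
with weights $c\geq\max(a,b)$ is another example.

\subsection{The Ising interface}
\label{sec:ising}

Consider the nearest-neighbour ferromagnetic Ising model on $\Z^3$, with
spins $\sigma_z=\pm1$, no external field and inverse temperature
$\beta>\beta_c$. Let $m^*>0$ be the spontaneous magnetization. A measure
is \emph{Gibbs in} a finite set if it is a mixture of Ising measures in
that set, with arbitrary boundary conditions.

For $w:\Z^2\to\R$, let $\sgn_w(z)$ be $+1$ if $k\leq w(x)$ and $-1$
otherwise, and put
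$D_L(w)=\{z: x\in\Lambda_L,\ |k-w(x)|\leq L\}$. The \emph{mean square
  width} of $\nu$ around $w$ is the second moment of the magnetization
deficit,
\begin{equation}
  \label{eq:Wising}
  W_L(\nu,w)=\frac1{L^2}\sum_{z\in D_L(w)}|k-w(x)|\,
  \big(m^*-\sgn_w(z)\,\nu(\sigma_z)\big)_+ .
\end{equation}
If the two pure phases were separated by the graph of a random function
$h$, this would be essentially $m^*$ times the mean of $(h-w)^2$. It is
bounded in $L$ for Dobrushin's horizontal interface at low temperature.
We set $\cS=\R^2$ and
\begin{equation}
  \label{eq:Vising}
  V_L(s)=\inf_{\nu,\,w}W_L(\nu,w).
\end{equation}
Here $w$ is any function with $\sup_x|w(x)-s\cdot x-t|\leq L^{1/20}$ for
some $t\in\R$, and $\nu$ is Gibbs in $D_L(w)$. We allow such $w$ so that
a large width cannot be explained by a deterministic distortion of the
plane of that size.

\subsection{Roughness}
\label{sec:results}

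\begin{thm}
  \label{thm:main}
  Consider a monotone height model, or the three-dimensional Ising
  model at any $\beta>\beta_c$.
  \begin{enumerate}
  \item For every compact $\mathcal K\subset\cS$ there is a constant $C$
    such that, for all $\delta>0$,
    \[
      \limsup_{L\to\infty}\ \Leb\{s\in\mathcal K: V_L(s)\leq\delta\log L\}
      \leq C\sqrt\delta,
    \]
    where $\Leb$ is outer Lebesgue measure.
  \item For almost every $s\in\cS$,
    \[
      \limsup_{L\to\infty}\frac{V_L(s)}{\log L}>0,
      \qquad\text{and}\qquad
      V_L(s)\geq\frac{\log L}{(\log\log L)^3}\quad\text{for all large }L.
    \]
  \end{enumerate}
\end{thm}

The proof is given in Subsection~\ref{sec:proof}. Since $V_L$ is an
infimum over all boundary conditions, the theorem applies in finite and
in infinite volume.

\begin{cor}[Interacting dimers]
  In a monotone height model, for almost every $s\in\cS$, every
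  $\mathcal L$-invariant gradient Gibbs measure of mean slope $s$ is
  rough: the quantity
  $L^{-2}\sum_{x\in\Lambda_L}\Var(h(x)-h(0))$ tends to infinity, and it
  exceeds a positive multiple of $\log L$ for infinitely many $L$.
\end{cor}

Indeed, after normalizing $h(0)=0$ the measure is Gibbs in $\Lambda_L$,
and the mean of $h(x)-s\cdot x$ is bounded.

\begin{cor}[Tilted Ising interfaces]
  Let $\beta>\beta_c$. For almost every $s\in\R^2$, no infinite-volume
  Gibbs measure $\nu$ satisfies
  \[
    \sup_{x\in\Z^2}\ \sum_{k\in\Z}|k-s\cdot x|\;
    \big|\nu(\sigma_{(x,k)})-m^*\sgn(s\cdot x-k)\big|<\infty .
  \]
  Moreover, for $w(x)=s\cdot x$, the measure with Dobrushin boundary
  condition $\sgn_w$ in any finite set containing $D_L(w)$ has width
  $W_L\geq\log L/(\log\log L)^3$ for all large $L$.
\end{cor}

\section{Interfaces in a weak field}
\label{sec:field}

In this section we place both models in a common auxiliary setting, and
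we prove two sum rules for its correlations.

\subsection{Reminders}

A nonnegative function $q$ on a product of totally ordered sets is
\emph{log-supermodular} if $q(i\vee j)\,q(i\wedge j)\geq q(i)\,q(j)$.
Let $q(\eta,\mathbf t)$ be log-supermodular jointly in binary variables
$\eta$ and real parameters $\mathbf t$. The four functions theorem
\cite{AD}, see also \cite{FKG,KR}, has the following consequences.
\begin{itemize}
\item The sum $\sum_\eta q(\eta,\mathbf t)$ is log-supermodular in
  $\mathbf t$.
\item Under the probability measure proportional to $q(\cdot,\mathbf t)$,
  increasing functions have nonnegative covariances.
\item This measure is stochastically increasing in $\mathbf t$.
\end{itemize}

We write $\Ent(\tau|P)$ for relative entropy and $I$ for mutual
information \cite{CT}. Jensen's inequality gives
\begin{equation}
  \label{eq:jensen}
  -\log P[e^{-f}]\leq\tau(f)+\Ent(\tau|P),\qquad
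  \Ent(\tau|P)\leq\log P\big[(d\tau/dP)^2\big].
\end{equation}
Suppose that $\xi=(\xi_Q)$ has independent centered coordinates bounded
by $\lambda$, and that $\eta$ has law $P^\xi$ given $\xi$. Then, for any
probability measure $P$ not depending on $\xi$,
\begin{equation}
  \label{eq:info}
  \E\Ent(P^\xi|P)\geq I(\xi;\eta)\geq\sum_Q I(\xi_Q;\eta)
  \geq\frac1{2\lambda^2}\sum_Q\E\big[\E[\xi_Q|\eta]^2\big].
\end{equation}
The last step is Pinsker's inequality.

\subsection{The slab model}

We use variables $\eta_z\in\{0,1\}$. For a height model
$\eta_{(x,k)}=\one_{k\leq h(x)}$, and we put $m^*=1$. For the Ising
model $\eta_z=(1+\sigma_z)/2$. In both cases $\varrho=(1-m^*)/2$ is the
density of minority spins in a pure phase.

Fix closed squares $S,S'\subset\cS$ with $S$ in the interior of $S'$.
For a height model, take $S'$ so small that a single $p$ satisfies
\eqref{eq:slack} for all $s\in S'$. For the Ising model, take $p=0$ and
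an integer $n_0>1+\max_{s\in S'}|s|$. Constants $c,C$ depend only on the
model and on $S,S'$.

Let $R$ be a large integer, let $\Lambda=\Lambda_R$, and let $\Lambda^+$
be the $n_0$-neighbourhood of $\Lambda$. We set $\ell=\sqrt{\log R}$ and
choose a thickness $H$ and a range of field strengths as follows:
\[
  \begin{array}{l|c|c}
    & H & [\mu_-,\mu_+]\\ \hline
    \text{height models} & \lceil R^{3/5}\rceil & [R^{-3/10},R^{-1/10}]\\
    \text{Ising model} & \lceil R^{1/3}\rceil & [R^{-3/5},R^{-2/5}]
  \end{array}
\]
For $\mu\in[\mu_-,\mu_+]$ and $R$ large, we have
\begin{equation}
  \label{eq:param}
  H/R\leq\mu,\quad \mu\ell^3\leq1,\qquad
  \text{and in the Ising case}\quad H^{-2}\leq\mu,\quad\mu\ell H\leq1.
\end{equation}

Given $s\in S'$, $u\in\R$, $v\in[0,\ell^2]$ and $g:\Lambda\to\R$ with
$|g|\leq H/4$, we define the \emph{boundary surface} $w$, the
\emph{attracting surface} $a$ and the \emph{slab} $D$ by
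\begin{gather*}
  w(x)=s\cdot x+p(x)+u,\qquad a(x)=w(x)+v+g(x),\\
  D=\{z:x\in\Lambda,\ w(x)-H<k\leq w(x)+H\}.
\end{gather*}
Configurations live on $\Lambda^+\times\Z$ and equal $\one_{k\leq w(x)}$
outside $D$. In the Ising case, their energy $\cH$ is $2\beta$ times the
number of edges with unequal spins. For a height model, it is
$\sum_{A\subset\Lambda^+}\Phi_A(h)$ if $\eta$ encodes an admissible $h$,
and $+\infty$ otherwise. The function $\lfloor w\rfloor$ is admissible
by \eqref{eq:slack}, because $d$ takes integer values.

Let $\varphi(t)=\ell\tanh(t/\ell)$. Fix a smooth
$\vartheta:\R\to[0,1]$ equal to $1$ on $(-\infty,-1]$ and to $0$ on
$[1,\infty)$. The \emph{confining potential} is
\begin{equation}
  \label{eq:U}
  \cU=\sum_{x\in\Lambda}\sum_{k\in\Z}\varphi(k-a(x))
  \big(\eta_z-\vartheta(k-a(x))\big)
  =\sum_{z\in D}|\varphi(k-a(x))|\,e_z+O(|\Lambda|),
\end{equation}
where $e_z=|\eta_z-\one_{k\leq a(x)}|$ indicates a spin on the wrong
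side of $a$. We write
\[
  F_\mu(g)=-\log\sum_\eta e^{-\cH-\mu\cU},
\]
and we denote the corresponding measure by $P_\mu^g$ and its expectation
by $\langle\cdot\rangle$. The free energy $F_0$ and the measure $P_0$ do
not depend on $g$ or $v$.

The weights are log-supermodular jointly in $\eta$ and the values of $w$
and $a$. Hence the spins have nonnegative covariances, and $P_\mu^g$ is
increasing in $w$ and $a$. Changing $u$ to $u+1$ shifts the measure up by
one step and leaves $F_\mu(g)$ unchanged.

\begin{lem}
  \label{lem:slab}
  Let $\mu\in[\mu_-,\mu_+]$.
  \begin{enumerate}
  \item There is a number $f$, depending only on the model, such that
    $|F_\mu(g)-fH|\Lambda||\leq C|\Lambda|$ whenever $|g|\leq1$.
  \item We have $\sum_{z\in D}(\varrho-\langle e_z\rangle)_+\leq C|\Lambda|$.
  \end{enumerate}
\end{lem}

\begin{proof}
  For a height model, (2) is trivial. There are at most $C^{|\Lambda|}$
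  admissible configurations, each with $|\cH|\leq C|\Lambda|$ and
  $\cU\geq-C|\Lambda|$. The configuration $\lfloor w\rfloor$ has
  $\mu\cU\leq C\mu\ell^3|\Lambda|$. This proves (1) with $f=0$.

  For the Ising model, $|D|=2H|\Lambda|$, the boundary of $D$ has at most
  $C|\Lambda|$ sites, and $|\mu\cU|\leq C|\Lambda|$ by \eqref{eq:param}.
  So (1) follows from Lemma~\ref{lem:volume}. The field acting on each
  $\eta_z$ is at most $\mu\ell$ in absolute value. By monotonicity and
  Lemma~\ref{lem:density},
  $\langle e_z\rangle\geq\varrho-C\mu\ell-Ce^{-c\dist(z,D^c)}$. Summing
  over $D$ gives (2).
\end{proof}

\subsection{Sum rules}

For $x,y\in\Lambda$, define
\begin{gather*}
  Y_x=\sum_k\varphi'(k-a(x))\,\eta_{(x,k)},\qquad
  \kappa_x=\sum_k\varphi''(k-a(x))\,\langle\eta_{(x,k)}\rangle,\\
  N_{xy}=\mu^2\Cov(Y_x,Y_y).
\end{gather*}
Then $N_{xy}\geq0$ and $|\kappa_x|\leq C$. Writing $\partial_x$ for the
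derivative in $g(x)$, we find
\begin{equation}
  \label{eq:deriv}
  \begin{split}
    \partial_xF_\mu&=-\mu\langle Y_x\rangle
    +\mu\sum_k(\varphi\vartheta)'(k-a(x))=O(\mu\ell),\\
    \partial_x\partial_yF_\mu&=\one_{x=y}\,\mu\Big(\kappa_x
    -\sum_k(\varphi\vartheta)''(k-a(x))\Big)-N_{xy}.
  \end{split}
\end{equation}
From now on, $\E$ includes an average over independent uniform variables
$u\in[0,1]$ and $v\in[0,\ell^2]$.

\begin{lem}[Vertical sum rule]
  \label{lem:row}
  For every fixed $s$, $g$ and $x\in\Lambda$,
  \begin{equation}
    \label{eq:row}
    \E\sum_yN_{xy}=\mu\,\E\kappa_x+O(\mu/\ell).
  \end{equation}
  Consequently, for every $\gamma:\Lambda\to\R$,
  \begin{equation}
    \label{eq:hess}
    \E\sum_{x,y}\gamma_x\gamma_y\,\partial_x\partial_yF_\mu
    =\frac12\sum_{x,y}(\gamma_x-\gamma_y)^2\,\E N_{xy}
    +O(\mu/\ell)\sum_x\gamma_x^2 .
  \end{equation}
\end{lem}

\begin{proof}
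  The sum $\sum_y\partial_x\partial_yF_\mu$ is the derivative in $v$ of
  $\partial_xF_\mu=O(\mu\ell)$. Its average over $v\in[0,\ell^2]$ is
  therefore $O(\mu/\ell)$. The sum of $(\varphi\vartheta)''$ in
  \eqref{eq:deriv} has average zero over $u$. This gives \eqref{eq:row},
  and \eqref{eq:hess} follows by expanding the square.
\end{proof}

The next lemma is the only place where we average over the slope.

\begin{lem}[Slope sum rule]
  \label{lem:slope}
  For each $s$, the function $g\mapsto\E F_\mu(g)$ is convex. For every
  $g$ with $|g|\leq1$, not depending on $s$, and every
  $\mu\in[\mu_-,\mu_+]$,
  \begin{equation}
    \label{eq:slope}
    \int_S\E\sum_{x,y\in\Lambda}|x-y|^2N_{xy}\,ds\leq C|\Lambda|.
  \end{equation}
\end{lem}

\begin{proof}
  We first smooth the dependence on the boundary surface. Give each
  $x\in\Lambda^+$ a ceiling $w^+(x)$ and a floor $w^-(x)$, equal to
  $w(x)\pm H$ on $\Lambda$ and to $w(x)$ elsewhere. Let $\omega$ be smooth
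  and nonincreasing, equal to $1$ on $(-\infty,0]$ and to $0$ on
  $[1,\infty)$. Replace the condition imposed outside $D$ by the factor
  \[
    \prod_{z\in\Lambda^+\times\Z}
    \omega\Big(\frac{k-w^+(x)}\varepsilon\Big)^{\eta_z}\,
    \omega\Big(\frac{w^-(x)-k}\varepsilon\Big)^{1-\eta_z},
  \]
  with $0^0=1$. Regard all the values of $w^+$, $w^-$ and $a$ as
  independent coordinates $\mathbf t=(t_i)$. Near the points considered,
  the partition function is positive and smooth, and we call
  $F^\varepsilon(\mathbf t)$ the free energy.

  The weight is log-supermodular in $(\eta,\mathbf t)$, so
  $\partial_i\partial_jF^\varepsilon\leq0$ for $i\neq j$. Also
  $F^\varepsilon$ is unchanged when $1$ is added to all coordinates.
  Hence $\partial_iF^\varepsilon(\mathbf t+u)$ is periodic in $u$, and
  $\sum_j\int_0^1\partial_i\partial_jF^\varepsilon\,du=0$. For any vector
  $(\gamma_i)$, it follows that
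  \begin{align}
    \sum_{i,j}\gamma_i\gamma_j\int_0^1\partial_i\partial_jF^\varepsilon\,du
    &=\frac12\sum_{i,j}(\gamma_i-\gamma_j)^2
    \int_0^1(-\partial_i\partial_jF^\varepsilon)\,du\notag\\
    &\geq\frac12\sum_{x,y\in\Lambda}(\gamma_x-\gamma_y)^2
    \int_0^1N^\varepsilon_{xy}\,du\ \geq0 .\label{eq:lovasz}
  \end{align}
  In the last line we kept only the coordinates $a(x)$, and
  $N^\varepsilon$ is computed in the smoothed model. For each $s$ and
  almost every $u$, the smoothed model coincides with the original one
  once $\varepsilon$ is small. At fixed $R$, both $F^\varepsilon$ and
  $N^\varepsilon$ are bounded uniformly in $\varepsilon$. So we may let
  $\varepsilon\to0$, and this proves the convexity in $g$.

  Changing $s_1$ moves every coordinate attached to the column $x$ at
  speed $x_1$, and similarly for $s_2$. Thus \eqref{eq:lovasz} gives, in
  the sense of distributions in $s$,
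  \[
    (\partial_{s_1}^2+\partial_{s_2}^2)\,\E F_\mu(g)
    \geq\frac12\,\E\sum_{x,y}|x-y|^2N_{xy}.
  \]
  Test this against a smooth nonnegative function equal to $1$ on $S$ and
  supported in the interior of $S'$. By Lemma~\ref{lem:slab}(1), the
  left-hand side gives at most $C|\Lambda|$.
\end{proof}

\section{The cost of confinement}
\label{sec:cost}

We now show that each dyadic value of $\mu$ contributes a definite
amount to the free energy, and we deduce Theorem~\ref{thm:main}.

\subsection{First estimates}

Let $b=\varrho\sum_{|k|\leq H}|\varphi(k)|$. This is the contribution of
the two pure phases to $\cU$, per column. The function
$\ell-|\varphi|$ is unimodal, bounded by $\ell$, and negligible beyond
$H/2$. Comparing its sums with its integral gives
\begin{equation}
  \label{eq:b}
  \varrho\sum_{z\in D}|\varphi(k-a(x))|=(b+O(\ell))\,|\Lambda|.
\end{equation}
We define the \emph{cost of confinement} at slope $s$ by
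\[
  \Theta(\mu)=\frac{\E[F_\mu(0)-F_0]}{\mu|\Lambda|}-b .
\]
The function $\mu\mapsto F_\mu(g)$ is concave with derivative
$\langle\cU\rangle$. Hence $\Theta$ is nonincreasing, and
$F_\mu(g)-F_0\geq\mu\langle\cU\rangle$. Combining this with
\eqref{eq:U}, \eqref{eq:b} and Lemma~\ref{lem:slab}(2), we obtain
\begin{equation}
  \label{eq:profile}
  \sum_{z\in D}|\varphi(k-a(x))|\,|\langle e_z\rangle-\varrho|
  \leq\frac{F_\mu(g)-F_0}\mu-b|\Lambda|+C\ell|\Lambda| .
\end{equation}
In particular
\begin{equation}
  \label{eq:lowtheta}
  \Theta(\mu)\geq-C\ell .
\end{equation}

Since $\varphi''$ is positive on $(-\infty,0)$ and negative on
$(0,\infty)$, we have
\begin{align*}
  \kappa_x&=\sum_{k\leq a(x)}\varphi''(k-a(x))
  -\sum_k|\varphi''(k-a(x))|\,\langle e_z\rangle\\
  &=m^*-\sum_k|\varphi''(k-a(x))|\,(\langle e_z\rangle-\varrho)+O(1/\ell).
\end{align*}
Moreover $|\varphi''|\leq2|\varphi|/\ell^2$, and the sites outside $D$
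contribute a negligible amount. So \eqref{eq:profile} yields
\begin{equation}
  \label{eq:kappa}
  \sum_{x\in\Lambda}|\kappa_x-m^*|\leq\frac2{\ell^2}
  \Big(\frac{F_\mu(g)-F_0}\mu-b|\Lambda|\Big)+\frac{C|\Lambda|}\ell .
\end{equation}

The following upper bound is proved in Sections~\ref{sec:upheight}
and~\ref{sec:upising}.

\begin{prop}
  \label{prop:upper}
  Let $R$ be large, $R^2\leq L\leq R^4$ and $s\in S$. If
  $V_L(s)\leq\log R$, then $\Theta(\mu)\leq C(V_L(s)+\ell)$ for all
  $\mu\in[\mu_-,\mu_+]$.
\end{prop}

\subsection{Random corrugations}

Fix $K$ with $2\leq K\leq(\log R)^{1/16}$, and set
\[
  \lambda=K^{-2},\qquad r=\lceil K\mu^{-1/2}\rceil .
\]
Choose disjoint $r\times r$ squares $Q\subset\Lambda$ covering at least
half of $\Lambda$, and let $\psi_Q(x)=\dist(x,Q^c)/r$. These functions
take values in $[0,1]$, and
\begin{equation}
  \label{eq:tent}
  \sum_Q\sum_x\psi_Q(x)^2\geq c|\Lambda|,\qquad
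  \sum_Q(\psi_Q(x)-\psi_Q(y))^2\leq\frac{2|x-y|^2}{r^2}.
\end{equation}
The \emph{random corrugation} is $g=\sum_Q\xi_Q\psi_Q$, where the
$\xi_Q$ are independent and uniform on $[-\lambda,\lambda]$. It is
bounded by $\lambda$ and is $(2\lambda/r)$-Lipschitz. In this subsection
$\E$ also averages over $\xi$, and over $\eta$ with law $P_\mu^g$.

Let $A_\mu(s,t)$ be the quantity
$|\Lambda|^{-1}\E\sum_{x,y}|x-y|^2N_{xy}$, with $N$ computed under
$P_\mu^{tg}$. Put $A_\mu(s)=A_\mu(s,1)+\int_0^1A_\mu(s,t)\,dt$. By
Lemma~\ref{lem:slope},
\begin{equation}
  \label{eq:A}
  \int_SA_\mu(s)\,ds\leq C,
\end{equation}
uniformly in $R$, $K$ and $\mu$.

\begin{prop}[Contribution of one scale]
  \label{prop:gain}
  There are $\varepsilon_0,c_0>0$ such that the following holds for
  large $R$. Let $s\in S$ and $\mu,2\mu\in[\mu_-,\mu_+]$. If
  $A_\mu(s)\leq\varepsilon_0K^2$ and $\Theta(\mu)\leq\varepsilon_0\ell^2$,
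  then
  \[
    \Theta(\mu)-\Theta(2\mu)\geq c_0K^{-4}.
  \]
\end{prop}

\begin{proof}
  The constants $c,C$ below do not depend on $\varepsilon_0$. Write
  $\epsilon=\varepsilon_0+1/\ell$, and note that
  $A_\mu(s)/r^2\leq\varepsilon_0\mu$.

  \smallskip
  \emph{Step 1: the corrugation is cheap.} Apply Taylor's formula to
  $t\mapsto F_\mu(tg)$. The linear term has mean zero because
  $\E\xi_Q=0$. By \eqref{eq:hess},
  \begin{equation}
    \label{eq:cheap}
    \E F_\mu(g)-\E F_\mu(0)
    \leq\frac{2\lambda^2}{r^2}A_\mu(s)|\Lambda|
    +\frac{C\lambda^2\mu|\Lambda|}\ell
    \leq C\epsilon\,\lambda^2\mu|\Lambda| .
  \end{equation}
  Inserting this in \eqref{eq:kappa}, we get under $P^g_\mu$
  \begin{equation}
    \label{eq:kappag}
    \E\sum_x|\kappa_x-m^*|\leq C\epsilon|\Lambda| .
  \end{equation}

  \smallskip
  \emph{Step 2: an estimator for $\xi_Q$.} Let
  $X_x=\sum_k\varphi'(k-w(x)-v)\,\eta_{(x,k)}$. This is $Y_x$ with $g$
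  replaced by $0$, so its definition does not involve $\xi$. Since
  $|(\log\varphi')'|\leq2/\ell$, the coefficients of $X_x$ and $Y_x$ agree
  within a factor $2$.

  Let $m_x^\pm$ be the mean of $X_x$ in the slab model with $g=0$ and
  with $u$ replaced by $u\pm\lambda$. By monotonicity,
  $m_x^-\leq\langle X_x\rangle\leq m_x^+$. We claim that
  $\Delta_x=m_x^+-m_x^-$ satisfies
  \begin{equation}
    \label{eq:Delta}
    0\leq\Delta_x\leq1,\qquad\E\Delta_x\leq2\lambda .
  \end{equation}
  To see this, let $q(t)$ be the probability that $\eta_{(x,0)}=1$ when
  $g=0$ and $u=t$. It is nondecreasing in $t$. By vertical invariance and
  $0\leq\varphi'\leq1$,
  \[
    \Delta_x\leq\sum_k\big(q(u+\lambda-k)-q(u-\lambda-k)\big).
  \]
  The sum is at most $1$ because $2\lambda\leq1$, and its integral over
  $u\in[0,1]$ is at most $2\lambda$.

  Now define
  \[
    T_Q=\sum_x\psi_Q(x)(X_x-m_x^-),\qquad Y_Q=\sum_x\psi_Q(x)Y_x .
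  \]
  The statistic $T_Q$ is a function of $(\eta,u,v)$ only. As all spin
  covariances under $P_\mu^g$ are nonnegative,
  \begin{equation}
    \label{eq:compare}
    \Var T_Q\leq4\Var Y_Q,\qquad\Cov(T_Q,Y_Q)\geq\tfrac12\Var Y_Q .
  \end{equation}
  By \eqref{eq:row},
  $\E\Var Y_Q\leq\mu^{-2}\sum_{x\in Q}\E\sum_yN_{xy}\leq Cr^2/\mu
  \leq C\lambda r^4$. By \eqref{eq:Delta},
  $\E\langle T_Q\rangle^2\leq r^2\sum_{x\in Q}\E\Delta_x\leq2\lambda r^4$.
  Therefore
  \begin{equation}
    \label{eq:second}
    \sum_Q\E T_Q^2\leq C\lambda r^2|\Lambda| .
  \end{equation}

  \smallskip
  \emph{Step 3: the interface follows the corrugation.} We have
  $\partial\langle T_Q\rangle/\partial\xi_Q=\mu\Cov(T_Q,Y_Q)$.
  Integration by parts in $\xi_Q$ and \eqref{eq:compare} give
  \[
    \E[\xi_QT_Q]=\E\Big[\frac{\lambda^2-\xi_Q^2}2\,\mu\Cov(T_Q,Y_Q)\Big]
    \geq\E\Big[\frac{\lambda^2-\xi_Q^2}4\,\mu\Var Y_Q\Big].
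  \]
  Furthermore,
  \[
    \mu^2\Var Y_Q=\sum_x\psi_Q(x)^2\sum_yN_{xy}
    -\frac12\sum_{x,y}(\psi_Q(x)-\psi_Q(y))^2N_{xy}.
  \]
  We apply \eqref{eq:row} for each fixed $\xi$, and use
  $\E[\lambda^2-\xi_Q^2]=2\lambda^2/3$. With \eqref{eq:tent} and
  \eqref{eq:kappag}, this gives
  \begin{align}
    \sum_Q\E[\xi_QT_Q]
    &\geq\frac{\lambda^2m^*}6\sum_{Q,x}\psi_Q(x)^2
    -C\lambda^2\Big(\E\sum_x|\kappa_x-m^*|+\frac{|\Lambda|}\ell
    +\frac{A_\mu(s)|\Lambda|}{\mu r^2}\Big)\notag\\
    &\geq c\lambda^2|\Lambda|,\label{eq:corr}
  \end{align}
  provided that $\epsilon$ is small enough.

  \smallskip
  \emph{Step 4: information costs free energy.} Let
  $\hat\xi_Q=\E[\xi_Q\,|\,\eta,u,v]$, so that
  $\E[\xi_QT_Q]=\E[\hat\xi_QT_Q]$. By the Cauchy--Schwarz inequality,
  \eqref{eq:second} and \eqref{eq:corr},
  \[
    \frac1{2\lambda^2}\sum_Q\E\hat\xi_Q^2
    \geq\frac{\big(\sum_Q\E[\xi_QT_Q]\big)^2}{2\lambda^2\sum_Q\E T_Q^2}
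    \geq\frac{c\lambda|\Lambda|}{r^2}\geq c\lambda^2\mu|\Lambda| .
  \]
  For fixed $u$ and $v$, the measure $P_0$ does not depend on $\xi$, and
  \[
    \log P_0\big[(dP_\mu^g/dP_0)^2\big]=2F_\mu(g)-F_{2\mu}(g)-F_0 .
  \]
  So \eqref{eq:jensen} and \eqref{eq:info} imply
  \[
    \E[2F_\mu(g)-F_{2\mu}(g)-F_0]\geq c\lambda^2\mu|\Lambda| .
  \]
  We bound $\E F_\mu(g)$ from above by \eqref{eq:cheap}. The convexity in
  Lemma~\ref{lem:slope} gives $\E F_{2\mu}(g)\geq\E F_{2\mu}(0)$. Hence
  \[
    2\mu|\Lambda|\big(\Theta(\mu)-\Theta(2\mu)\big)
    =\E[2F_\mu(0)-F_{2\mu}(0)-F_0]
    \geq(c-C\epsilon)\lambda^2\mu|\Lambda| .
  \]
  Taking $\varepsilon_0$ small and $R$ large completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
\label{sec:proof}

Let $J=\lfloor\frac15\log_2R\rfloor$ and $\mu_j=2^j\mu_-$, so that
$\mu_J\leq\mu_+$. Define
\[
  \mathcal B(R,K)=\Big\{s\in S:\ \sum_{j=0}^{J-1}A_{\mu_j}(s)
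  >\tfrac12\varepsilon_0K^2J\Big\}.
\]
By \eqref{eq:A}, this set has measure at most $C/K^2$. We claim that, for
some $c_1>0$ and all large $R$,
\begin{equation}
  \label{eq:key}
  V_L(s)\geq c_1K^{-4}\log R\qquad
  \text{for all }s\in S\setminus\mathcal B(R,K)\text{ and }R^2\leq L\leq R^4 .
\end{equation}
Suppose that this fails for some $s$ and $L$. If $c_1$ is small,
Proposition~\ref{prop:upper} gives $\Theta(\mu_j)\leq\varepsilon_0\ell^2$
for all $j\leq J$. At least $J/2$ indices $j<J$ satisfy
$A_{\mu_j}(s)\leq\varepsilon_0K^2$. As $\Theta$ is nonincreasing,
Proposition~\ref{prop:gain}, Proposition~\ref{prop:upper} and
\eqref{eq:lowtheta} give
\[
  \tfrac12c_0K^{-4}J\leq\Theta(\mu_0)-\Theta(\mu_J)
  \leq Cc_1K^{-4}\log R+C\ell .
\]
Since $K^{-4}\log R\geq(\log R)^{3/4}$ is much larger than $\ell$, this
is impossible for small $c_1$ and large $R$. This proves \eqref{eq:key}.

For small $\delta$, take $R=\lfloor\sqrt L\rfloor$ and
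$K=(c_1/4\delta)^{1/4}$. Then \eqref{eq:key} shows that, for large $L$,
the set $\{s\in S:V_L(s)\leq\delta\log L\}$ is contained in a measurable
set of measure at most $C\sqrt\delta$. Covering $\mathcal K$ by finitely
many squares $S$ proves (1). By Fatou's lemma, the set of $s\in S$ with
$\limsup V_L(s)/\log L<\delta$ has outer measure at most $C\sqrt\delta$.
Letting $\delta\to0$ gives the first assertion of (2) on $S$.

Finally take $R_n=2^{2^n}$ and $K_n=n^{2/3}$. By the Borel--Cantelli
lemma, almost every $s\in S$ lies in only finitely many sets
$\mathcal B(R_n,K_n)$. The intervals $[R_n^2,R_n^4]$ cover all large
$L$, and on the $n$-th interval $\log\log L$ is of order $n$. So
\eqref{eq:key} gives $V_L(s)\geq c\log L/(\log\log L)^{8/3}$ for large
$L$, which implies the second assertion. Countably many squares $S$
cover $\cS$. \hfill$\square$

\section{Confining a height function}
\label{sec:upheight}

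In this section we prove Proposition~\ref{prop:upper} for height models.
Here $b=0$ and $g=0$, and the slab condition reads
$|h-\lfloor w\rfloor|\leq H$. For a boundary condition $\zeta$ on
$\Lambda^+\setminus\Lambda$, let $F_\mu^\zeta$ be the free energy of the
slab model with boundary values $\zeta$ instead of $\lfloor w\rfloor$.

\begin{lem}
  \label{lem:glue}
  Suppose that $\zeta$ extends to an admissible function on $\Lambda^+$
  with $|h-\lfloor w\rfloor|\leq H$. Then
  $F_0^\zeta\leq F_0+CRH$ and $F_\mu(0)\leq F_\mu^\zeta+CRH$.
\end{lem}

\begin{proof}
  By \eqref{eq:slack}, there is $\varepsilon_1>0$ such that
  $\lfloor w+\chi\rfloor$ is admissible for every
  $\varepsilon_1$-Lipschitz function $\chi$. Let $\mathcal A$ be the band
  of points of $\Lambda$ whose distance to $\Lambda^c$ lies between
  $3H/\varepsilon_1$ and $3H/\varepsilon_1+n_0$, and let
  $\chi=\varepsilon_1\dist(\cdot,\mathcal A)$. For an admissible $h$ with
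  $|h-\lfloor w\rfloor|\leq H$, put
  \[
    \tilde h=\lfloor w-\chi\rfloor\vee\big(h\wedge\lfloor w+\chi\rfloor\big).
  \]
  This function is admissible and lies between $h$ and
  $\lfloor w\rfloor$. It equals $\lfloor w\rfloor$ on $\mathcal A$. It
  equals $h$ at distance at least $(H+1)/\varepsilon_1$ from $\mathcal A$,
  and in particular outside $\Lambda$.

  Fix one such function $h_0$. Map each $h$ to the function equal to
  $\tilde h$ inside the band and to $\tilde h_0$ elsewhere. The image is
  admissible, obeys the slab condition and has the boundary values of
  $h_0$. Only $CRH$ heights are changed. So the map changes $\cH$ by at
  most $CRH$ and, for given boundary values of $h$, it is at most
  $C^{RH}$-to-one.

  Taking $h_0$ with boundary values $\zeta$ gives the first inequality.
  For the second, take $h_0=\lfloor w\rfloor$. Each changed height then
  moves towards $\lfloor w\rfloor$, which is within $\ell^2+1$ of $a$. It
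  therefore increases $\mu\cU$ by at most $C\mu\ell^3\leq C$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:upper} for height models]
  Write $V=V_L(s)+1$, and choose $\nu$ and $t$ for which the average in
  \eqref{eq:Vheight} is at most $V$. Fix $u$ and $v$. By averaging over
  translations in $\mathcal L$, and then adding an integer to $h$, we
  obtain a measure which is Gibbs in $\Lambda$, still denoted $\nu$, with
  \[
    \sum_{x\in\Lambda^+}\nu\big[(h(x)-w(x)-v)^2\big]\leq CV|\Lambda| .
  \]
  Let $\mathcal E$ be the event that $|h-\lfloor w\rfloor|\leq H$ on
  $\Lambda^+$. Admissible functions are uniformly Lipschitz. Off
  $\mathcal E$, there are therefore at least $cH^2$ sites of $\Lambda^+$
  with $|h-w-v|\geq H/2$. Markov's inequality gives
  $\nu(\mathcal E^c)\leq CVR^2/H^4\leq1/2$ for large $R$.

  Given $\mathcal E$ and the boundary values $\zeta$, the law of $h$ is
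  that of the slab model with $\mu=0$ and boundary condition $\zeta$.
  Since $|\varphi(t)|\leq|t|$, we have
  $\cU\leq C\sum_x((h(x)-a(x))^2+1)$. So for some $\zeta$, the mean of
  $\cU$ under this law is at most $CV|\Lambda|$. Jensen's inequality gives
  $F_\mu^\zeta-F_0^\zeta\leq C\mu V|\Lambda|$. By Lemma~\ref{lem:glue} and
  $RH\leq\mu|\Lambda|$, we conclude that
  $F_\mu(0)-F_0\leq C\mu V|\Lambda|$.
\end{proof}

\section{Confining the Ising interface}
\label{sec:upising}

We now prove Proposition~\ref{prop:upper} for the Ising model. The main
task is to insert the floor and ceiling of the slab. Each changes the
free energy by an amount of order one per column, so the two must cancel
from $F_\mu-F_0$ with an error of order $\mu$ only.

\begin{lem}
  \label{lem:walls}
  Let $|g|\leq2R^{1/5}$, let $\nu$ be Gibbs in $D$, and put
  \[
    W=\frac1{|\Lambda|}\sum_{z\in D}|k-a(x)|\,(\nu(e_z)-\varrho)_+ .
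  \]
  Then $F_\mu(g)-F_0\leq\mu|\Lambda|\,(b+CW+C\ell)$.
\end{lem}

\begin{proof}
  For an integer $n\in[H/4,H/2]$, let
  $\Gamma=\{z\in D:|k-w(x)|\leq n\}$, and let $D^+$ and $D^-$ be the parts
  of $D$ above and below $\Gamma$. Let $\Sigma^\pm$ be the set of
  $z\in\Gamma$ with $\pm(k-w(x))>n-n_0$. All neighbours of $D^\pm$ in
  $\Gamma$ belong to $\Sigma^\pm$. On $\Sigma^\pm$ we have
  $|k-a(x)|\geq H/8$. Averaging over $n$, we can choose $n$ such that
  \begin{equation}
    \label{eq:cut}
    \sum_{z\in\Sigma^+\cup\Sigma^-}(\nu(e_z)-\varrho)_+
    \leq CW|\Lambda|/H^2 .
  \end{equation}

  Let $\tau$ be the following measure: draw $\eta$ on $\Gamma$ from $\nu$,
  and complete it on $D^\pm$ with the conditional law of $P_0$. The
  boundary condition of the slab model is $0$ next to $D^+$ and $1$ next
  to $D^-$. By monotonicity, $\tau(e_z)\leq\nu(e_z)$ for all $z\in D$. So
  \eqref{eq:U} and \eqref{eq:b} give
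  \begin{equation}
    \label{eq:tauU}
    \tau(\cU)\leq|\Lambda|\,(b+W+C\ell).
  \end{equation}

  It remains to bound $\Ent(\tau|P_0)=\Ent(\nu_\Gamma|P_{0,\Gamma})$,
  where the subscript denotes the marginal on $\Gamma$. Write $\nu$ on $D$
  as a mixture of the Ising measures $\nu^\zeta$ with boundary conditions
  $\zeta$. Up to an additive constant,
  \[
    \log\frac{d\nu^\zeta_\Gamma}{dP_{0,\Gamma}}=G^++G^-+G^{\mathrm{side}} .
  \]
  The term $G^{\mathrm{side}}$ comes from the edges between $\Gamma$ and
  $D^c$, and $|G^{\mathrm{side}}|\leq CRH$. The term $G^\pm$ is the
  logarithm of the ratio of the partition functions of $D^\pm$ with the
  two boundary conditions. It depends only on the spins in $\Sigma^\pm$,
  and it changes by at most $C$ when one of them is flipped. Since $\zeta$
  is at least $0$ and at most $1$, log-supermodularity shows that $G^+$ is
  increasing and $G^-$ is decreasing.

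  Adding the nonnegative quantity $\Ent(P_{0,\Gamma}|\nu^\zeta_\Gamma)$,
  we get
  \[
    \Ent(\nu^\zeta_\Gamma|P_{0,\Gamma})
    \leq(\nu^\zeta-P_0)(G^+)+(\nu^\zeta-P_0)(G^-)+CRH .
  \]
  Let $\pi^0$ be the Ising measure in $D$ with all boundary spins equal to
  $0$. Both $P_0$ and $\nu^\zeta$ dominate $\pi^0$. Using a monotone
  coupling for the second inequality,
  \[
    (\nu^\zeta-P_0)(G^+)\leq(\nu^\zeta-\pi^0)(G^+)
    \leq C\sum_{z\in\Sigma^+}\big(\nu^\zeta(\eta_z)-\pi^0(\eta_z)\big).
  \]
  By Lemma~\ref{lem:density},
  $\sum_{z\in\Sigma^+}(\varrho-\pi^0(\eta_z))\leq CR$. The term with $G^-$
  is symmetric. We average over $\zeta$, using the convexity of relative
  entropy, and apply \eqref{eq:cut} and \eqref{eq:param}:
  \[
    \Ent(\tau|P_0)\leq C\big(W|\Lambda|/H^2+RH\big)\leq C\mu|\Lambda|(W+1).
  \]
  Together with \eqref{eq:tauU} and the first inequality in
  \eqref{eq:jensen}, this proves the lemma.
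\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:upper} for the Ising model]
  Write $V=V_L(s)+1$. Choose $w^*(x)=s\cdot x+t+g^*(x)$ with
  $|g^*|\leq L^{1/20}$, and $\nu$ Gibbs in $D_L(w^*)$, such that
  $W_L(\nu,w^*)\leq V$. Let $y$ range over $\{0,\ldots,L-R\}^2$. Fix
  $x_0\in\Lambda$, let $\bar g$ be the average of $g^*(x_0+y)$ over $y$,
  and define on $\Lambda$
  \[
    g^y(x)=g^*(x+y)-\bar g .
  \]
  Since $L\leq R^4$, we have $|g^y|\leq2R^{1/5}$.

  Fix $u$, $v$ and $y$. The attracting surface built from $g^y$ differs
  from $w^*(\cdot+y)$ by a constant. Translate $\nu$ horizontally by $-y$,
  and vertically by an integer which brings this constant into $[0,1)$.
  The translated measure is Gibbs in $D$. Its quantity $W$ in
  Lemma~\ref{lem:walls} is at most $C(W^y+1)$. Here $W^y$ is
  $|\Lambda|^{-1}$ times the part of the sum in \eqref{eq:Wising} coming
  from the columns in $\Lambda+y$. The average of $W^y$ over $y$ is at
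  most $CV$.

  Let $\hat g$ be the average of $g^y$ over $y$. Lemma~\ref{lem:walls} and
  the convexity in Lemma~\ref{lem:slope} give
  \[
    \E[F_\mu(\hat g)-F_0]\leq\mu|\Lambda|\,(b+CV+C\ell).
  \]
  Finally $\hat g(x_0)=0$, and $|\hat g|\leq CRL^{1/20}/L\leq1$ because
  $L\geq R^2$. By \eqref{eq:deriv}, replacing $\hat g$ by $0$ changes
  $F_\mu$ by at most $C\mu\ell|\Lambda|$.
\end{proof}

\section{Conclusion}
\label{sec:conc}

We have shown that the roughness of dimer surfaces persists, at almost
every slope, under monotone interactions of any strength and in the
Ising model at any subcritical temperature. The proof uses monotonicity,
invariance under vertical shifts, and a bound on the free energy per
column.

The exceptional set in Theorem~\ref{thm:main} cannot be empty in
general, since it contains the slopes of gaseous dimer phases and
Dobrushin's horizontal interface. For the Ising model one expects the
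coordinate planes to be the only exceptions. A proof along our lines
would require a bound on $A_\mu(s)$ at a given slope. It would also be
desirable to replace the second moment by a statement in probability,
namely that the measures with tilted Dobrushin boundary conditions
converge to a mixture of the two pure phases.

Upper bounds on the width, and convergence to the Gaussian free field,
are not addressed here. Nor do we treat interactions between dimers that
are not monotone, for which the covariances $N_{xy}$ may be negative.

\appendix

\section{The pure Ising phases}
\label{sec:bulk}

Here $D$ is any finite subset of $\Z^3$, and $\partial D$ is its outer
vertex boundary. We write $\pi$ for the minus state, so that
$\pi(\eta_z)=\varrho$.

\begin{lem}
  \label{lem:volume}
  There is a number $f_0$ such that the zero-field partition function in
  $D$, with any boundary condition $\zeta$, satisfies
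  $|\log Z_D^\zeta-f_0|D||\leq C|\partial D|$.
\end{lem}

\begin{proof}
  Let $\mathsf H$ denote Shannon entropy under $\pi$. Let $\mathsf h$ be
  the conditional entropy of $\eta_0$ given the spins which precede it in
  lexicographic order. The chain rule gives
  $\mathsf H(\eta_D|\eta_{D^c})\leq\mathsf h|D|\leq\mathsf H(\eta_D)$. By
  the Markov property, the two extreme terms differ by at most
  $|\partial D|\log2$.

  The mean of $\log Z_D^\zeta$ over $\zeta$ distributed as $\pi$ equals
  $\mathsf H(\eta_D|\eta_{D^c})$ minus the mean energy of the edges meeting
  $D$. The latter is a constant times $|D|$, up to $C|\partial D|$.
  Changing $\zeta$ changes $\log Z_D^\zeta$ by at most $C|\partial D|$.
\end{proof}

\begin{lem}
  \label{lem:density}
  Let $\beta>\beta_c$ and $t\geq0$. Consider the Ising measure in $D$ with
  all boundary spins $\eta$ equal to $0$ and with the additional weight
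  $\exp(-t\sum_{z\in D}\eta_z)$. Under this measure, the probability that
  $\eta_z=1$ is at least $\varrho-Ct-Ce^{-c\dist(z,D^c)}$. The same holds
  with $0$ and $1$ exchanged.
\end{lem}

\begin{proof}
  We use two published results. For $\beta>\beta_c$, Duminil-Copin,
  Goswami and Raoufi \cite{DGR} proved that
  $\Cov_\pi(\eta_z,\eta_{z'})\leq e^{-c|z-z'|}$. The GHS inequality
  \cite{GHS} states that, when all external fields favour $0$, these
  covariances decrease as the fields become stronger. This includes
  infinite fields, that is, conditioning spins to be $0$.

  Start from $\pi$, and condition the spins $z'\in\partial D$ to be $0$,
  one at a time. Each step lowers the mean of $\eta_z$ by
  \[
    \frac{\Cov(\eta_z,\eta_{z'})}{\mathbb P(\eta_{z'}=0)}\leq2e^{-c|z-z'|}.
  \]
  Turning on the field in $D$ then lowers it by at most
  $t\sum_{z'}e^{-c|z-z'|}$.
\end{proof}

\end{document}
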